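# Grayson's theorem in an incompressible fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large-data global regularity for the two-dimensional two-phase Navier–Stokes/mean curvature flow system, with arbitrary viscosities and surface tension, in a convex container. Interfaces never pinch, collide or touch the wall. Each one stays regular until it disappears in a round point, at a time determined by its initial area. We also prove Grayson's theorem, with uniqueness, for curve shortening in any prescribed divergence-free field of the critical class $L^\infty_tL^2_x\cap L^2_tH^1_x$. Both results rest on a scale-invariant chord-arc estimate, proved by a two-point energy method.

## 1. Introduction

A plane curve that moves by curvature in an ambient field $u$ has inward normal velocity
$$V=\kappa+u\cdot\nu. \tag{1}$$
For $u=0$, every embedded closed curve shrinks to a round point [GH, Gr]. Cuthbertson, Wheeler and Wheeler [CWW] study forced flows as a model for curves in winds and fluid currents. They prove that small, sufficiently convex curves in a smooth steady field shrink to round points, and that convexity can otherwise be lost. They also allow compressible fields and a constant normal force, which we do not consider.

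In a real fluid the field is unsteady, only its energy is controlled, and the curve acts back on it. The standard model couples (1) to
$$\partial_tu+u\cdot\nabla u-\operatorname{div}(2\mu Du)+\nabla p=\sigma\kappa\nu\,\mathcal H^1|_{\Gamma_t},\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{2}$$
Here $Du$ is the symmetric gradient and $\sigma>0$. The viscosity $\mu$ switches between two constants $\mu_\pm>0$ across the interface $\Gamma_t$. This system is the sharp-interface limit of the Navier–Stokes/Allen–Cahn equations.

### Previous results

*Prescribed fields.* Smooth steady fields fall under the theory of Angenent [An] and Oaks [Oa], which gives a Grayson-type theorem. For subcritical Sobolev fields, Takasao and Tonegawa [TT] constructed weak flows, and [KT] gives partial regularity. Liu and Tonegawa [LT1] constructed Brakke flows, possibly with multiplicity, for fields in the critical class $L^\infty_tL^2_x\cap L^2_tH^1_x$. They note that no analogue of the subcritical regularity theorem is known there, and their density-ratio bound is only $L^2$ in time.

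*The coupled system.* Strong solutions exist for a short time, by Maekawa [Ma] and Abels–Moser [AM]. Global weak solutions were obtained for shear-thickening fluids in [LST]. For Newtonian fluids they were obtained in 2026, by Poiatti [Po] and, as integral Brakke flows on the torus with equal viscosities, by Liu and Tonegawa [LT2]. These theories allow singularities and changes of topology. To my knowledge, no global regularity result for large data was known, even for one curve and equal viscosities.

### New results

Write $E_t$ for the region inside a Jordan curve $\Gamma_t$. The curve *shrinks to a round point at time $T$* if, for some $x_*$, the curves $(\Gamma_t-x_*)/\sqrt{2(T-t)}$ converge to the unit circle in Hausdorff distance as $t\uparrow T$.

A solution of (1)–(2) is *strong* on a compact interval $I$ if:

- the interface consists of disjoint Jordan curves in $\Omega$, locally graphs $h(x,t)$ with $h_{xx}$ and $h_t$ continuous;
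- $u\in H^1(I;L^2)\cap L^\infty(I;H^1_0)$;
- $\|u\|_{H^2(\Omega\setminus\Gamma_t)}+\|\nabla p\|_{L^2(\Omega\setminus\Gamma_t)}\in L^2(I)$.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be smooth, bounded and convex. Let $\Gamma_0$ be a union of disjoint smooth Jordan curves $\Gamma^1_0,\dots,\Gamma_0^N\subset\Omega$, and let $u_0\in H^1_0(\Omega)\cap H^2(\Omega\setminus\Gamma_0)$ be divergence-free. Put $T_j=|E^j_0|/2\pi$. Then (1)–(2) has a global solution*
$$u\in C([0,\infty);L^2)\cap L^2(0,\infty;H_0^1),\qquad \Gamma_t=\bigcup_{j:\,T_j>t}\Gamma^j_t,$$
*with these properties.*

1. *It is strong on every compact subinterval of $[0,\infty)\setminus\{T_1,\dots,T_N\}$.*
2. *Each $\Gamma^j_t$ shrinks to a round point at time $T_j$.*
3. *It is the only strong solution with these data before time $\min_jT_j$.*

For one curve this determines the whole evolution, since after $T_1$ the velocity solves the ordinary two-dimensional Navier–Stokes equations. For several curves we do not claim uniqueness after the first extinction.

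For a prescribed rough field, call a family of Jordan curves a *Jordan flow* if:

- $\Gamma_t$ is continuous in Hausdorff distance, and $1_{E_t}$ is continuous in $L^1$;
- $\Gamma_t$ is an $H^2$ curve for a.e. $t$, with bounded length and $\iint\kappa^2\,ds\,dt<\infty$ on compact time intervals;
- Brakke's inequality holds: for all compactly supported $C^1$ functions $\phi\ge0$,
$$\int_{\Gamma_0}\phi(\cdot,0)\,ds+\int\!\!\int_{\Gamma_t}\big[\phi_t+(\nabla\phi\cdot\nu-\phi\kappa)(\kappa+u\cdot\nu)\big]ds\,dt\ge0. \tag{3}$$

For two points on a curve of length $L$, let $d$ be their distance and $\ell\le L/2$ the length of the shorter arc between them.

**Theorem 2.** *Let $u\in L^\infty_{\rm loc}([0,\infty);L^2(\mathbb R^2))\cap L^2_{\rm loc}([0,\infty);H^1(\mathbb R^2))$ be divergence-free. Every smooth Jordan curve $\Gamma_0$ has a unique Jordan flow on $[0,T)$, where $T=|E_0|/2\pi$. It satisfies $\ell\le Cd$ at all times, and $\ell/d\to1$ as $d\to0$, locally uniformly in $t<T$. It shrinks to a round point at time $T$.*

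For a finite measure $m$ on $\mathbb R^2$, put $\mathfrak D(m)=\sup_{x,r}m(B_r(x))/r$. Say that $g(t)\ge 0$ *controls* $u$ if
$$\int|u(\cdot,t)|^2dm\le g(t)\,\mathfrak D(m)+g(t)^2\,m(\mathbb R^2)\quad\text{for every }m. \tag{4}$$
One choice is $g=\|u\|_{L^\infty}$. Another is $g=C_0\|u\|_{L^2}\|\nabla u\|_{L^2}$, by the Meyers–Ziemer inequality [MZ]:
$$\int|w|^2dm\le C_0\,\mathfrak D(m)\,\|w\|_{L^2}\|\nabla w\|_{L^2},\qquad w\in H^1(\mathbb R^2). \tag{5}$$
Following Huisken [Hu], put
$$\lambda=\frac L\pi\sin\frac{\pi\ell}L,\qquad Z=\frac\lambda d,\qquad K(t)=\sup_{\Gamma_t\times\Gamma_t}Z\ge1.$$
A *classical flow* is a family of smooth Jordan curves, $C^1$ in time together with all spatial derivatives, that solves (1) for a continuous divergence-free field.

**Theorem 3.** *Consider a classical flow whose field is controlled by $g$. Put $G=\int g^2dt$ and $\omega(\delta)=\sup_t\int_t^{t+\delta}g^2$.*

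1. *$K(t)\le Ce^{CG}K(0)^2$, with an absolute constant $C$.*
2. *For each $\varepsilon>0$ there is $r_\varepsilon>0$, depending only on $\varepsilon,\Gamma_0,G,\omega$, such that $Z\le1+\varepsilon$ whenever $\lambda\le r_\varepsilon$.*

### Sharpness

*Incompressibility is needed.* Take a compactly supported radial field with outward speed $1/r\mp\operatorname{sgn}(r-1)|r-1|^\alpha$ near $r=1$, where $\frac12<\alpha<1$. It lies in $H^1\cap C^\alpha$. Concentric circles obey $r'=\mp\operatorname{sgn}(r-1)|r-1|^\alpha$. With one sign, disjoint circles collide. With the other, uniqueness fails.

*The time exponent $2$ is optimal.* Let $\Gamma$ be any smooth Jordan curve of area $2\pi$. The function $-\frac12x\cdot\nu-\kappa$ has mean zero on $\Gamma$, so it equals $U\cdot\nu$ for a divergence-free $U\in C_c^\infty$. Then $\sqrt{1-t}\,\Gamma$ solves (1) with $u=(1-t)^{-1/2}U(x/\sqrt{1-t})$. This field lies in $L^\infty_tL^2_x\cap L^q_tH^1_x$ for every $q<2$, and the limiting shape is arbitrary.

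### Method

Huisken's maximum principle argument compares the velocities of nearby points, so it needs Lipschitz control of $u$. We use instead a two-point operator for which $\log d$ is exactly caloric when $u=0$. For divergence-free $u$, the extra term is a derivative in precisely the directions that this operator diffuses. It can therefore be integrated by parts and absorbed.

The use of (5) together with a curvature bound for density ratios comes from [LT1]. Writing $u\cdot\nu$ as a tangential derivative of the stream function is also used in [LT2].

## 2. A two-point calculus

Orient curves positively. Let $J$ be rotation by $\pi/2$, let $\tau$ be the unit tangent, and let $\nu=J\tau$. Write $u=J\nabla\psi$, so that $f:=u\cdot\nu=\partial_s\psi$. Parametrize the flow so that $\gamma_t=(\kappa+f)\nu$. Then $\partial_t\,ds=-\kappa(\kappa+f)\,ds$.

Consider points $\gamma_1,\gamma_2$ on one classical flow, or on two disjoint flows in the same field. Subscripts on $\tau,\nu,\kappa,f$ refer to these points. We write $\partial_i$ for the arclength derivatives and $\iint$ for integration against $ds_1ds_2$. Define
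$$\mathcal L=\partial_1^2+\partial_2^2+2(\tau_1\cdot\tau_2)\partial_1\partial_2,\qquad \Box=\partial_t-\mathcal L,\qquad \mathcal Dw=(\partial_1w)\tau_1+(\partial_2w)\tau_2.$$
The chain rule reads $\Box\,\Phi(w)=\Phi'(w)\Box w-\Phi''(w)|\mathcal Dw|^2$. Put
$$z=\gamma_1-\gamma_2,\qquad \Psi=\psi(\gamma_1)-\psi(\gamma_2),\qquad Y=\frac{(z\cdot\nu_1)\partial_1+(z\cdot\nu_2)\partial_2}{d^2},\qquad \varkappa^2=\kappa_1^2+\kappa_2^2.$$
With $x_\theta=\theta\gamma_1+(1-\theta)\gamma_2$, put
$$U^2=|u(\gamma_1)|^2+|u(\gamma_2)|^2+\int_0^1|u(x_\theta)|^2d\theta.$$
Note that $|\Psi|\le Ud$.

**Lemma 4.** *Let $F\ge0$ be $C^2$ in space and $C^1$ in time, and let $H\ge0$ be $C^1$. Assume both vanish near $\{d=0\}$, and put $W=\log F$ where $F>0$. Then*
$$\Box\log d=Y\Psi, \tag{6}$$
$$\frac d{dt}\iint F\le\iint F\Big[\Box W-\tfrac13|\mathcal DW|^2-\tfrac18\varkappa^2+2U^2\Big], \tag{7}$$
$$\Big|\iint H\,Y\Psi\Big|\le C\iint U\big(|\mathcal DH|+H\varkappa+H|\mathcal D\log d|\big), \tag{8}$$
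$$\iint U^2F\le\delta\iint F(|\mathcal DW|^2+\varkappa^2)+C_\delta\,g^2\iint F\qquad(\delta>0). \tag{9}$$

*Proof of (6).* Let $\Pi_i=\tau_i\otimes\tau_i$ and $S=|\tau_1\cdot\nu_2|$. The matrix $\Pi_1-\Pi_2$ is symmetric and trace-free, and $(\Pi_1-\Pi_2)^2=S^2I$. For any function $h(z)$,
$$\mathcal Dh=(\Pi_1-\Pi_2)\nabla h,\qquad \mathcal Lh=\nabla h\cdot(\kappa_1\nu_1-\kappa_2\nu_2)+\nabla^2h:(\Pi_1-\Pi_2)^2.$$
Hence $\Box h=\nabla h\cdot(f_1\nu_1-f_2\nu_2)-S^2\Delta h$. Take the harmonic function $h=\log|z|$, and use $\partial_1\Psi=f_1$ and $\partial_2\Psi=-f_2$. This proves (6). It also shows that $|\mathcal D\log d|=S/d$.

*Proof of (7).* We have
$$\frac d{dt}\iint F=\iint F\big[\Box W-|\mathcal DW|^2-\varkappa^2-\kappa_1f_1-\kappa_2f_2\big]+\iint\mathcal LF.$$
Integration by parts gives
$$\iint\mathcal LF=-\iint(\kappa_1\nu_1+\kappa_2\nu_2)\cdot\mathcal DF\le\iint F\big(\tfrac34\varkappa^2+\tfrac23|\mathcal DW|^2\big).$$
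Finally, $|\kappa_if_i|\le\frac18\kappa_i^2+2f_i^2$.

*Proof of (8).* Since $YH=d^{-2}z\cdot J\mathcal DH$, we have $|YH|\le|\mathcal DH|/d$. If $\alpha_i$ is the angle from $z$ to $\tau_i$, then
$$\operatorname{div}Y=-\frac{\kappa_1\cos\alpha_1+\kappa_2\cos\alpha_2}d+\frac{\sin2\alpha_1-\sin2\alpha_2}{d^2},$$
and $|\sin2\alpha_1-\sin2\alpha_2|\le2S$. Integrate by parts and use $|\Psi|\le Ud$.

*Proof of (9).* Let $m_\theta$ be the image of $F\,ds_1ds_2$ under $x_\theta$. By symmetry assume $\theta\ge\frac12$. Put
$$X=\partial_1+(\tau_1\cdot\tau_2)\partial_2,\qquad e=Xx_\theta=\theta\tau_1+(1-\theta)(\tau_1\cdot\tau_2)\tau_2.$$
Then $\frac12\le|e|\le1$, $XF=\tau_1\cdot\mathcal DF$, and $|Xe|+|\operatorname{div}X|\le C\varkappa$. The field
$$\xi(y)=\frac{y-y_0}{\sqrt{r^2+|y-y_0|^2}}$$
has $|\xi|\le1$ and $\nabla\xi\ge0$ everywhere, and $\nabla\xi\ge I/(3r)$ on $B_r(y_0)$. Expanding $\iint\operatorname{div}\big(F\,(\xi(x_\theta)\cdot e)\,X\big)=0$ therefore gives
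$$\mathfrak D(m_\theta)\le C\iint F(|\mathcal DW|+\varkappa).$$
Now apply (4) and Young's inequality. ∎

**Proposition 5 (avoidance).** *Two disjoint classical flows in the same field satisfy*
$$\frac d{dt}\iint d^{-3}\le Cg^2\iint d^{-3}.$$
*If $\int g^2<\infty$, their distance stays bounded below as long as their lengths do.*

*Proof.* Take $F=d^{-3}$. By (6) and (8), $\iint F\,\Box W\le C\iint UF(|\mathcal DW|+\varkappa)$. Insert this in (7), and use Young's inequality and (9). If the distance $\delta$ between the curves is smaller than both lengths, then $\iint d^{-3}\ge c/\delta$. ∎

## 3. Proof of Theorem 3

### The evolution of $\lambda$

Integrating $\partial_s(\xi\cdot\tau)$ over an arc $I$, with $\xi$ as above, gives
$$\mathfrak D(\mathcal H^1|_I)\le3\Big(2+\int_I|\kappa|\Big). \tag{10}$$
Let $\langle\cdot\rangle_I$ denote the average over $I$. By (4), (10) and Young's inequality, every arc, including the whole curve, satisfies
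$$\langle|\kappa f|\rangle_I\le\delta\big(\langle\kappa^2\rangle_I+|I|^{-2}\big)+C_\delta g^2.$$

Now let $I$ be the shorter arc between the two points. Put
$$\zeta=\frac{\pi\ell}L,\qquad \beta=\zeta\cot\zeta\in[0,1),\qquad P=\beta\langle\kappa^2\rangle_I+(1-\beta)\langle\kappa^2\rangle_\Gamma,\qquad Q=P+\lambda^{-2}.$$
Off the diagonal $\lambda$ is smooth in space, and $\partial_t\log\lambda=\beta\ell_t/\ell+(1-\beta)L_t/L$. Therefore
$$|\partial_t\log\lambda+P|\le\delta Q+C_\delta g^2,\qquad -\mathcal L\log\lambda=\frac{|\tau_1-\tau_2|^2}{\lambda^2},\qquad|\mathcal D\lambda|\le2. \tag{11}$$

**Lemma 6.** *Where $Z\ge1+\varepsilon$, we have $\Box\log\lambda\le-c_\varepsilon Q+C_\varepsilon g^2$.*

*Proof.* Let $\Delta=\lambda^2P-|\tau_1-\tau_2|^2$. Since $\lambda^2Q\le\Delta+5$, it suffices by (11) to bound $\Delta$ below by a positive constant depending only on $\varepsilon$.

Put $x=\ell\int_I\kappa^2$ and $M=(2\pi)^{-2}L\int_\Gamma\kappa^2\ge1$. The function $h(x)=4\sin^2\big(\frac12\min(\sqrt x,\pi)\big)$ is concave. Its tangent line at $4\zeta^2$ is
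$$h_\zeta(x)=\frac{\sin\zeta\cos\zeta}\zeta\,x+4(1-\beta)\sin^2\zeta.$$
Since $\int_I|\kappa|\le\sqrt x$, we have $|\tau_1-\tau_2|^2\le h(x)$. Thus
$$\Delta\ge\big[h_\zeta(x)-h(x)\big]+4(M-1)(1-\beta)\sin^2\zeta,$$
and both terms are nonnegative.

Suppose $\Delta\to0$ along a sequence of curves and pairs of points. Pass to a subsequence on which $\zeta$ converges.

- If $\zeta\to0$, then $x\to0$, because $h$ is bounded and $h(x)<x$ for $x>0$. Hence $Z\le\ell/d\to1$.
- Otherwise $M\to1$. After scaling to $L=2\pi$, this says $\int(\kappa-1)^2\to0$. Up to rigid motions the curves converge in $C^1$ to the unit circle, so again $Z\to1$.

Both cases contradict $Z\ge1+\varepsilon$. ∎

### The energy estimate

Fix $\varepsilon\in(0,1]$, a time $t_0$, a point $x_0$ and a radius $r>0$. For $t\le t_0$ put
$$R^2=r^2+t_0-t,\qquad \varrho^2=R^2+|\gamma_1-x_0|^2+|\gamma_2-x_0|^2+\lambda^2,\qquad F=(Z-1-\varepsilon)_+^k\,\varrho^{-3}.$$
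The exponent $k\ge12$ will depend only on $\varepsilon$. The function $F$ vanishes near the diagonal.

We have $\Box|\gamma_i-x_0|^2=2f_i\nu_i\cdot(\gamma_i-x_0)-2$ and $|\mathcal L\lambda^2|\le8$. Together with (11), this gives
$$|\mathcal D\log\varrho|\le C/\lambda,\qquad|\Box\log\varrho|\le C(Q+U^2+g^2),$$
with absolute constants.

On $\{F>0\}$ put $v=\log Z$ and $q=Z/(Z-1-\varepsilon)\ge1$. Then
$$\mathcal DW=kq\,\mathcal Dv-3\mathcal D\log\varrho,\qquad \Box W=kq\,\Box v+k(q^2-q)|\mathcal Dv|^2-3\Box\log\varrho.$$
The first identity gives $kq^2|\mathcal Dv|^2\le\frac2k|\mathcal DW|^2+C\lambda^{-2}$. Choose $k$ so that $kc_\varepsilon$ exceeds the total absolute constant in front of $Q$ by at least $1$. From now on, constants may depend on $\varepsilon$. By (6) and Lemma 6,
$$\Box W\le-kq\,Y\Psi+\tfrac16|\mathcal DW|^2-\lambda^{-2}+Cq(U^2+g^2).$$

Let $\mathcal E=|\mathcal DW|^2+\varkappa^2+\lambda^{-2}$. We have
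$$|\mathcal D\log q|\le q|\mathcal Dv|\le C\sqrt{\mathcal E},\qquad |\mathcal D\log d|\le|\mathcal Dv|+2/\lambda\le C\sqrt{\mathcal E}.$$
So (8) gives $|\iint qF\,Y\Psi|\le C\iint UqF\sqrt{\mathcal E}$. Inequality (7) now yields
$$\frac d{dt}\iint F\le-\frac1{16}\iint F\mathcal E+C\iint q^2F\,(U^2+g^2).$$
Treating $Z\ge4$ and $Z<4$ separately shows that $q^2F\le C(F+\varrho^{-3})$. By (9),
$$\frac d{dt}\iint F\le Cg^2\iint F+C\iint(U^2+g^2)\varrho^{-3}. \tag{12}$$

Since $\ell\le\frac\pi2Kd$, we have $\mathfrak D(\mathcal H^1|_\Gamma)\le CK$. Summing over dyadic annuli gives
$$\int_\Gamma(R^2+|x-x_0|^2)^{-p/2}ds\le CKR^{1-p}\qquad(p=2,3).$$
Hence $\iint\varrho^{-3}\le CK^2/R$. The image of $\varrho^{-3}ds_1ds_2$ under $x_\theta$ has $\mathfrak D\le CK^2/R^2$. Indeed, for $\theta\ge\frac12$ and fixed $\gamma_2$, the set of $s_1$ with $x_\theta$ in a given ball of radius $\rho$ has measure at most $CK\rho$.

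Put $\bar K=\max_{[0,t_0]}K$. Then (4), (12) and Gronwall's inequality give
$$\iint F\Big|_{t_0}\le Ce^{CG}\Big[\iint F\Big|_{0}+\bar K^2\int_0^{t_0}\Big(\frac g{R^2}+\frac{g^2}R\Big)dt\Big].$$

### From the integral to a pointwise bound

Suppose a pair at time $t_0$ has $Z=\bar Z\ge1+2\varepsilon$. Let $x_0$ be one of its points and let $r$ be its value of $\lambda$. The functions $d$ and $\lambda$ are $1$-Lipschitz in each variable. So on a square of side $c\varepsilon r/\bar Z$ about this pair, $Z-1-\varepsilon\ge c\varepsilon\bar Z$ and $\varrho\le Cr$. Thus $\iint F|_{t_0}\ge c\bar Z^{k-2}/r$, and
$$\bar Z^{k-2}\le Ce^{CG}\Big[r\iint F\Big|_{0}+\bar K^2\int_0^{t_0}\Big(\frac{rg}{R^2}+\frac{rg^2}R\Big)dt\Big]. \tag{13}$$

*Part 1.* Take $\varepsilon=1$. If the maximum of $K$ over a time interval $[0,t]$ is at least $3$, choose $t_0$ and the pair to attain it. The first term in brackets is at most $CK(0)^{k+2}$. The time integral is at most $\sqrt G+G$, because $\int r^2R^{-4}dt\le1$. Hence $\bar K^{k-4}\le Ce^{CG}K(0)^k$, which proves part 1.

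*Part 2.* At time $0$, $F$ is supported where $\lambda\ge c(\Gamma_0,\varepsilon)$, so the first term is $O(r)$. Splitting the time integral at $t_0-\delta$ bounds it by
$$\sqrt{\omega(\delta)}+\omega(\delta)+r\delta^{-1/2}(\sqrt G+G).$$
Take $\delta=r$. By part 1, the right side of (13) tends to zero with $r$, while the left side is at least $1$. So $r$ is bounded below. ∎

## 4. Consequences for classical flows

In this section, constants and rates of convergence depend only on $\Gamma_0,G,\omega$, unless stated otherwise. Since $\int f\,ds=0$, we have $|E_t|=2\pi(T-t)$ with $T=|E_0|/2\pi$. Put $\rho_t=\sqrt{2(T-t)}$.

**Lemma 7.**

1. *$L(t)\asymp\rho_t$, and $\int_t^{t'}\!\int\kappa^2\le C\rho_t$ for $t<t'$.*
2. *$d_H(\Gamma_t,\Gamma_{t'})+|E_t\triangle E_{t'}|\le C|t-t'|^{1/2}$.*
3. *A flow defined on all of $[0,T)$ shrinks to a round point.*

*Proof.* Let $x\in\Gamma_t$ and $\rho\le\frac14\operatorname{diam}\Gamma_t$. Choose $y\in\Gamma_t$ with $|y-x|\ge2\rho$. For a.e. $r<\rho$, the circle $\partial B_r(x)$ crosses each of the two arcs from $x$ to $y$ an odd number of times. So on each side of $\Gamma_t$, some arc of this circle joins these two arcs. Its endpoints have $\ell\ge2r$, hence $d\ge cr$. Integrating in $r$ gives
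$$|B_\rho(x)\cap E_t|\ge c\rho^2,\qquad|B_\rho(x)\setminus E_t|\ge c\rho^2. \tag{14}$$

(1) Theorem 3 gives $\operatorname{diam}\Gamma_t\ge cL$. So (14) and the isoperimetric inequality give $L\asymp\rho_t$. The estimate after (10) gives $L'\le-\frac12\int\kappa^2+Cg^2L$, which we integrate.

(2) Let $\phi$ be a cutoff for $B_\rho(x)$ in $B_{2\rho}(x)$. Then
$$\frac d{dt}\int\phi^2\le-\frac12\int\phi^2V^2+C\int(|\nabla\phi|^2+\phi^2f^2)\le-\frac12\int\phi^2V^2+C(\rho^{-1}+g+g^2\rho).$$
If $|t-t'|\le\rho^2$, it follows that $\iint\phi^2V^2\,ds\,dt\le C\rho$ between these times. Hence
$$|(E_t\triangle E_{t'})\cap B_\rho(x)|\le C\rho|t-t'|^{1/2}.$$
By (14), $\Gamma_{t'}$ must meet $B_\rho(x)$ when $\rho$ is a large multiple of $|t-t'|^{1/2}$. This proves the Hausdorff bound for $|t-t'|\le c(T-t)$. Summing over a geometric sequence of times removes this restriction. The area bound follows, since $E_t\triangle E_{t'}$ is swept by the intermediate curves.

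(3) As $t\to T$ we have $\lambda\le L\to0$, so $K(t)\to1$ by Theorem 3.

Take any sequence of curves of length $2\pi$, parametrized by arclength with mean zero, for which $K\to1$. A uniform limit $\gamma$ has $|\gamma'|\le1$ and $|\gamma(s_1)-\gamma(s_2)|\ge2|\sin\frac{s_1-s_2}2|$. By Wirtinger's inequality,
$$8\pi^2\le\iint|\gamma(s_1)-\gamma(s_2)|^2=4\pi\int|\gamma|^2\le4\pi\int|\gamma'|^2\le8\pi^2.$$
Equality shows that $\gamma$ is the unit circle and that the convergence is strong in $H^1$.

Let $p(t)$ be the centroid of $E_t$. We conclude that $(\Gamma_t-p(t))/\rho_t$ tends to the unit circle, and that $\|\gamma-p+\rho_t\nu\|_{L^2(ds)}=o(\rho_t^{3/2})$. Since $\int\kappa\nu\,ds=0$,
$$\pi\rho_t^2|p'|=\Big|\int(\gamma-p)(\kappa+f)\,ds\Big|\le\rho_t^{3/2}\big(o(1)\|\kappa\|_{L^2}+C\|f\|_{L^2}\big).$$
On $[t,\frac{t+T}2]$ we have $\int\|\kappa\|_{L^2}^2\le C\rho_t$ and $\int\|f\|_{L^2}^2\le C\int(g+g^2\rho_t)=o(\rho_t)$. So $p$ moves by $o(\rho_t)$ on this interval. Summing dyadically gives $p(t)=x_*+o(\rho_t)$. ∎

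**Lemma 8.** *Let $T'<T$, and suppose $\|f\|_{L^p_tL^2_s}\le M$ for some $p>4$. There are $r_0,\alpha,C>0$, depending also on $T',p,M$, with the following property. For $t_0\le T'$ and $x_0\in\Gamma_{t_0}$, the flow in $B_{r_0}(x_0)\times[t_0-r_0^2,t_0]$ is a single graph $h(x,t)$, with*
$$|h_x|\le1,\qquad[h_x]_{C^{\alpha,\alpha/2}}\le C,\qquad|h(x,t)-h(x,t')|\le C|t-t'|^{(1+\alpha)/2}.$$

*Proof.* For $t<0$ set $\Gamma_t=\Gamma_0$ and $f=-\kappa$. Fix a small $\varepsilon$, to be chosen below. By Theorem 3 and the lower bound on $L$, there is a small $r\le1$ such that $d\le r$ implies $\ell\le(1+\varepsilon)d$.

Let $\Theta(t)$ be the largest oscillation of the tangent angle on an arc of length $r$. We may assume $\Theta(0)<1/100$. Suppose $\Theta\le1/100$ up to time $t_0$, and let $x_0\in\Gamma_{t_0}$.

By Lemma 7, $d_H(\Gamma_t,\Gamma_{t_0})\le r/1000$ for $t_0-cr^2\le t\le t_0$. At these times $\Gamma_t\cap B_{r/4}(x_0)$ lies in one almost straight arc of length $r$, and that arc is almost parallel to the tangent at $(x_0,t_0)$. So it is a graph over this tangent for $|x|<r/10$, with $|h_x|\le1$. The graph satisfies
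$$h_t=(\arctan h_x)_x+b,\qquad |b|\le2|f|.$$

The slope $w=h_x$ solves $w_t=\big((1+w^2)^{-1}w_x+b\big)_x$. After parabolic scaling to unit size, $b$ has $L^p_tL^2_x$ norm at most $CMr^{1/2-2/p}\le CM$. Bounded solutions of such an equation satisfy an interior Hölder estimate when $p>4$ [LSU, Ch. III, §10]. At time $t_0$ this gives
$$|\tau(s)-\tau(s')|\le C(|s-s'|/r)^\alpha,$$
with $C,\alpha$ independent of $r$ and $\varepsilon$.

If $\Theta(t_0)=1/100$, then some arc $I$ of length $r$ has
$$1-d^2/r^2=\big\langle|\tau-\langle\tau\rangle_I|^2\big\rangle_I\ge c_1>0,$$
with $c_1$ independent of $\varepsilon$. This is impossible for small $\varepsilon$. So $\Theta$ never reaches $1/100$, and the graph estimates hold at all times.

For the last estimate, average the equation over an interval of length $\delta=|t-t'|^{1/2}$. This gives $|h(x,t)-h(x,t')|\le C(\delta^{1+\alpha}+\delta^{3/2-2/p})$. Decrease $\alpha$ if necessary. ∎

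**Continuation.** Suppose that near the curve, $u$ and its spatial derivatives are bounded and Lipschitz in time. Lemma 8 and Schauder estimates then bound all derivatives of the curve up to any $T'<T$. Theorem 3 keeps it uniformly embedded. By short-time existence, the classical flow exists on all of $[0,T)$.

## 5. Proof of Theorem 2

**Existence.** Mollify $u$ in space and time to obtain fields $u_n$. They are controlled by $g_n=C\|\nabla u_n\|_{L^2}$, which converge in $L^2(0,T)$. So Theorem 3 and Lemma 7 hold uniformly for the classical flows $\Gamma^n_t$, $0\le t<T$.

A subsequence converges in Hausdorff distance, uniformly in time, to a family $\Gamma_t$. For fixed $t$, the constant-speed parametrizations are uniformly bi-Lipschitz. Hence $\Gamma_t$ is a Jordan curve and $1_{E^n_t}\to1_{E_t}$ in $L^1$. The area law, continuity in time and roundness pass to the limit. So do the bounds on $\ell/d$, by lower semicontinuity of length.

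At a fixed time, convergence is in $C^1$ and weakly in $H^2$ along any subsequence with $\int\kappa_n^2$ bounded. Since $\iint\kappa_n^2\,ds\,dt\le C$, the limit is an $H^2$ curve for a.e. $t$, and the lengths converge in measure. Along a further subsequence, $\Gamma^n_t\to\Gamma_t$ as varifolds for a.e. $t$. The curvature vectors converge weakly, and $\iint\phi\kappa^2$ is lower semicontinuous.

By (5),
$$\int_0^T\!\!\int_{\Gamma^n_t}|u_n-u_m|^2\le C\int_0^T\|\nabla(u_n-u_m)\|_{L^2}\,dt,$$
and likewise on $\Gamma_t$. So in the terms involving $u_n$ we may substitute a fixed smooth $u_m$, with arbitrarily small error. Letting $n\to\infty$ and then $m\to\infty$ proves (3).

**Uniqueness.** We first extend Proposition 5 to Jordan flows. By (5) and (10), such a flow has $\iint|u|^2\,ds\,dt<\infty$ on compact time intervals.

For $\phi\ge0$, inequality (3) bounds the derivative of the nonnegative BV function $t\mapsto\int_{\Gamma_t}\phi$ from above. For two Jordan flows, the product rule gives
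$$\frac d{dt}\iint F\le\iint\sum_{i=1}^2(\nabla_{x_i}F\cdot\nu_i-\kappa_iF)(\kappa_i+f_i) \tag{15}$$
whenever $F=\phi_1(x_1)\phi_2(x_2)$ with $\phi_i\ge0$. Bernstein polynomials on a large cube approximate any smooth $F\ge0$ in $C^1$ by sums of such products. So (15) holds for $F=d^{-3}$ as long as the flows are disjoint.

The proof of Proposition 5 bounds the right side of (15) by $Cg^2\iint F$ through a computation at a fixed time. By approximation, that bound holds for $H^2$ curves and $H^1$ fields. Hence initially disjoint Jordan flows stay disjoint, and by continuity nested ones stay nested.

Now take smooth curves $\Gamma_0^-$ and $\Gamma_0^+$ just inside and just outside $\Gamma_0$, and evolve them by the construction above. Every Jordan flow from $\Gamma_0$ satisfies $E^-_t\subset E_t\subset E^+_t$ while $\Gamma^-_t$ exists. By the area law, $|E_t^+\setminus E_t^-|=|E_0^+\setminus E_0^-|$, which is arbitrarily small. This determines $E_t$. ∎

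## 6. Proof of Theorem 1

Let $A$ be the Stokes operator, and let $\mathbb V_b=D(A^{b/2})$ with norm $\|\cdot\|_b$. Negative indices are defined by duality. We use these standard facts.

- $\mathbb V_b=H^b\cap\mathbb V_0$ for $0\le b<\frac12$, and $\mathbb V_b=H^b\cap\mathbb V_1$ for $1\le b\le2$ [FM].
- Extension by zero maps $\mathbb V_b$ into $H^b(\mathbb R^2)$ for $0\le b<\frac32$.
- The indicator of a Lipschitz domain is a multiplier on $H^s(\mathbb R^2)$ for $|s|<\frac12$ [St].

Write (2) as $u'+A_tu=\mathcal N$, where
$$\langle A_tv,w\rangle=\int2\mu\,Dv:Dw,\qquad\mathcal N=\sigma\mathcal F_t-u\cdot\nabla u,\qquad\langle\mathcal F_t,w\rangle=\int_{\Gamma_t}\kappa\nu\cdot w.$$
With $\bar\mu=\frac12(\mu_++\mu_-)$, we have
$$A_t=\bar\mu(A+B_t),\qquad\|B_t\|_{\mathbb V_1\to\mathbb V_{-1}}\le\vartheta:=\frac{|\mu_+-\mu_-|}{\mu_++\mu_-}<1.$$

### Step 1. Approximate solutions

Let $P_n$ be the projection onto the first $n$ eigenfunctions of $A$. Couple (1) to
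$$u'+P_nA_tu=P_n\mathcal N,\qquad u=P_nu,\qquad u(0)=P_nu_0.$$
This is a quasilinear parabolic equation coupled to an ODE whose coefficients are locally Lipschitz in the $C^1$ norm of the curves. It is solvable for a short time by contraction. It satisfies
$$\frac d{dt}\Big(\frac12\|u\|_0^2+\sigma\mathcal H^1(\Gamma_t)\Big)+\langle A_tu,u\rangle+\sigma\int_{\Gamma_t}\kappa^2=0. \tag{16}$$

Extend $u$ by zero. It is controlled by $g=C\|u\|_1$, and $\int g^2\le C$ uniformly in $n$. Theorem 3(1) bounds the chord-arc constant of each curve, and Proposition 5 separates different curves.

To separate a curve from the wall, reflect both the curve and $u$ across a supporting line of $\Omega$. The sum of $u$ and its reflection is divergence-free, is controlled by $Cg$, and moves both the curve and its mirror image. Proposition 5 applies, uniformly over all supporting lines.

For fixed $n$, both $u$ and $u'$ are bounded in a finite-dimensional space of smooth fields. Here we use $|\langle\mathcal F_t,w\rangle|\le\mathcal H^1(\Gamma_t)\|\nabla w\|_{L^\infty}$. By the continuation statement in §4, each curve lives until exactly $T_j$. We then delete it and continue. So the approximate solutions are global.

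In Steps 2 and 3 we work on an arbitrary bounded time interval. All constants there are independent of $n$.

### Step 2. The velocity is subcritical

Let $w_\delta$ be a mollification of $w\in\mathbb V_1$. The density ratios of the curves are bounded, so (5) gives
$$\|w-w_\delta\|_{L^2(\Gamma_t)}\le C\delta^{1/2}\|w\|_1,\qquad\|\nabla w_\delta\|_{L^2(\Gamma_t)}\le C\delta^{-1/2}\|w\|_1.$$
Integrate by parts in $\langle\mathcal F_t,w_\delta\rangle$ and take $\delta=\|\kappa\|_{L^2}^{-1}$. This gives $\|\mathcal F_t\|_{-1}\le C\|\kappa\|_{L^2}^{1/2}$. By (16), $\mathcal F$ is bounded in $L^4_t\mathbb V_{-1}$.

We now use a perturbation argument of Meyers type. Let $N_q$ be the norm of the map
$$\Phi\mapsto\bar\mu\int_0^te^{-\bar\mu(t-t')A}\Phi(t')\,dt'$$
from $L^q\mathbb V_{-1}$ to $L^q\mathbb V_1$. The energy estimate gives $N_2\le1$, and maximal regularity [dS] gives $N_4<\infty$. By interpolation we can fix $q\in(2,4)$ with $\vartheta N_q<1$.

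Put $\Phi=u'+\bar\mu Au=P_n(\mathcal N-\bar\mu B_tu)$ and $X(t)=\|\Phi\|_{L^q(0,t;\mathbb V_{-1})}$. Since $\|e^{-tA}\|_{\mathbb V_{-1}\to L^4}\le Ct^{-3/4}$, the Hardy–Littlewood–Sobolev inequality gives
$$\|u\|_{L^{q^*}(0,t;L^4)}\le C(1+X(t)),\qquad \frac1{q^*}=\frac1q-\frac14.$$
By (16), $u$ is bounded in $L^4_{t,x}$. Split time into boundedly many intervals $[t_i,t_{i+1}]$ on which this norm is at most a small number $\varepsilon$. Using $\|u\cdot\nabla u\|_{-1}\le\|u\|_{L^4}^2$ and Hölder's inequality,
$$X(t_{i+1})\le C(1+X(t_i))+(\vartheta N_q+C\varepsilon)X(t_{i+1}).$$
So $X$ is bounded. Consequently
$$u\text{ is bounded in }L^q\mathbb V_1\cap L^\infty\mathbb V_s\quad\text{for every }s<1-2/q. \tag{17}$$

It follows that $g^2$ is uniformly integrable. By (5), $f$ is bounded in $L^{2q}_tL^2(\Gamma_t)$, and $2q>4$. Therefore Lemmas 7 and 8 apply to every curve, uniformly in $n$.

### Step 3. Classical regularity of the interface

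Work on a compact interval $[t_1,t_2]$ containing no $T_j$. There the curves are uniformly $C^{1,\alpha}$ and uniformly separated.

By the multiplier property, $B_t:\mathbb V_{1+s}\to\mathbb V_{-1+s}$ is bounded for $0\le s<\frac12$. By interpolation, its norm is at most $(1+\vartheta)/2$ for $s\le s_0$, with some $s_0>0$. Let $\hat A_t=P_nA_tP_n$. On the range of $P_n$, we then have $\|\hat A_tv\|_{-1+s}\asymp\|v\|_{1+s}$ for such $s$.

Hence $\|\hat A_t^{b/2}v\|_0\asymp\|v\|_b$. This holds first for $|b|\le1$ by interpolation, and then for $|b|\le1+s_0$. The spectral theorem gives
$$\|e^{-r\hat A_t}v\|_b\le Cr^{-(b-a)/2}\|v\|_a,\qquad-1-s_0\le a\le b\le1+s_0. \tag{18}$$

Suppose the local graphs at times $t,t'$ differ by at most $\delta$. Then the viscosities differ only in strips of thickness $\delta$. Apply the embedding $H^s(\mathbb R)\subset L^{2/(1-2s)}(\mathbb R)$ across these strips. For $0\le s,s'<\frac12$ this gives
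$$\|(A_t-A_{t'})v\|_{-1-s'}\le C\delta^{s+s'}\|v\|_{1+s}. \tag{19}$$

Freezing the operator at the final time gives
$$u(t)=e^{-(t-t_0)\hat A_t}u(t_0)+\int_{t_0}^te^{-(t-t')\hat A_t}P_n\big[(A_t-A_{t'})u(t')+\mathcal N(t')\big]dt'. \tag{20}$$
Fix $0<s<\min(s_0,\frac18,1-\frac2q)$ and put $y(t)=\|u(t)\|_{1+s}$. There are three terms to estimate in the integral.

*Viscosity.* Lemma 8 allows $\delta=C|t-t'|^{(1+\alpha)/2}$ in (19). By (18), this term contributes at most $C(t-t')^{-1+s\alpha}y(t')$. The kernel is integrable because $\alpha>0$.

*Convection.* The Sobolev product rule and (17) give
$$\|u\cdot\nabla u\|_{-1+2s}\le C\|u\|_{1/2+s}^2\le C\|u\|_s\|u\|_{1+s}\le Cy.$$

*Surface tension.* The trace map $H^{1-2s}(\mathbb R^2)\to H^{1/2-2s}(\Gamma_t)$ gives
$$\|\mathcal F_t\|_{-1+2s}\le C\|\tau\|_{H^{1/2+2s}}\le C\|\tau\|_{C^{3/4}}.$$
In local coordinates,
$$h_t-\frac{h_{xx}}{1+h_x^2}=u_2-u_1h_x, \tag{21}$$
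and the leading coefficient is uniformly Hölder. Interior $W^{2,1}_p$ estimates with large $p$ [LSU, Ch. IV] give, for small $\delta$,
$$\|\tau(t)\|_{C^{3/4}}\le C\delta^{-1}+C\sup_{[t-\delta,t]}\|u\|_{L^\infty}\le C\delta^{-1}+C\sup_{[t-\delta,t]}y.$$

By (18), the last two terms enter (20) with the integrable kernel $(t-t')^{-1+s/2}$. Taking $t_0=t-\delta$, we obtain, for some $\eta>0$,
$$y(t)\le C\delta^{-1}+C\delta^\eta\sup_{[t-2\delta,t]}y.$$
Choose $\delta=\varepsilon(t-t_1)$ with $\varepsilon$ small. The last term can be absorbed, and $\sup(t-t_1)y(t)\le C$.

If $t_1=0$, take instead $t_0=\max(0,t-\delta)$ with a fixed small $\delta$. Use $u_0\in\mathbb V_{1+s}$ and the stationary extension of the curves to negative times. This gives $\sup y\le C$.

So, locally away from the $T_j$, $u$ is bounded in $L^\infty\mathbb V_{1+s}$ and $u'$ is bounded in $L^\infty\mathbb V_{-1+s}$. Hence $u$ is uniformly Hölder in space and time. Schauder estimates for (21) bound $h$ in $C^{2+\beta,1+\beta/2}$ for some $\beta>0$.

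### Step 4. The limit

By the Aubin–Lions and Arzelà–Ascoli theorems, a subsequence converges. The velocities converge strongly in $L^2_{t,x}$ on bounded time intervals, and locally uniformly away from the $T_j$. The curves converge in $C^{2,1}$ away from the $T_j$.

The limit satisfies (1), and $u'+A_tu=\mathcal N$ holds in $L^2_{\rm loc}([0,\infty);\mathbb V_{-1})$. In particular $u\in C([0,\infty);L^2)$. All the bounds above persist. Since Lemma 7(3) holds uniformly in $n$, each curve shrinks to a round point at its time $T_j$.

### Step 5. The limit is strong

For $C^2$ interfaces we have the usual transmission estimate
$$\|v\|_{H^2(\Omega\setminus\Gamma_t)}\le C\|A_tv\|_0, \tag{22}$$
together with the corresponding piecewise $H^1$ bound for the pressure. To see this, flatten the interface by $(x,y)\mapsto(x,y-h(x))$. The coefficients become Lipschitz in $x$, so difference quotients in $x$ give $\partial_xv\in H^1$ and $\partial_xp\in L^2$. The equations then give $\partial_y^2v$ and $\partial_yp$ on each side.

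By interpolation, $\|A_t^{b/2}v\|_0$ controls $\|\nabla v\|_{H^{b-1}(\Omega\setminus\Gamma_t)}$ for $1\le b\le2$. It therefore controls $\|v\|_{C^{b-1}}$ for $1<b<2$. By the multiplier property, it is equivalent to $\|v\|_b$ for $|b|<\frac32$.

We also have
$$\|\mathcal F_t\|_e\le C\|\kappa\|_{C^\gamma}\qquad\text{for }-\tfrac12<e<\gamma-\tfrac12<\tfrac12. \tag{23}$$
Indeed, extend the curvature of the $j$th curve to $\tilde\kappa_j\in H^{1+e}(\mathbb R^2)$. Then $\langle\mathcal F_t,w\rangle=-\sum_j\int_{E^j_t}\nabla\tilde\kappa_j\cdot w$, and the multiplier property applies.

Now use (20) for the limit, without $P_n$ and with $t_0=0$. Since $h_t$ is bounded, (19) holds with $\delta=C|t-t'|$. When we estimate $\|A_t^{b/2}u(t)\|_0$:

- the viscosity kernel is integrable if $u\in L^\infty\mathbb V_{1+s}$ and $b<1+2s+s'$;
- the kernel multiplying $\|\mathcal N\|_e$ is integrable if $b<2+e$;
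- the initial term is at most $Ct^{-(b-b_0)/2}$ for any $0\le b_0\le b$ with $b_0<\frac32$, because $u_0\in\mathbb V_{b_0}$.

*First pass.* Use the exponent $s$ of Step 3 and $s'$ close to $\frac12$. By (23), $\mathcal N\in L^\infty\mathbb V_e$ for some $e>-\frac12$. We obtain $u\in L^\infty\mathbb V_b$ for all $b<\frac32$, and $\|u(t)\|_{C^{1/2+\eta}}\le Ct^{-\eta}$ for a small $\eta>0$.

Interior Schauder estimates require Hölder continuity only in space [Br]. Applied to (21) on cylinders of radius $c\sqrt t$, they give $\|\kappa(t)\|_{C^{1/2+\eta}}\le Ct^{-1/3}$.

*Second pass.* Now (23) and $u\in L^\infty\mathbb V_{7/5}$ give $\|\mathcal N(t)\|_e\le Ct^{-1/3}$ for some $e>0$. Take $s=s'=\frac25$, $b=2$ and $b_0=\frac43$. Then
$$\|A_tu(t)\|_0+\|u'(t)\|_0\le Ct^{-1/3}.$$
This is square integrable, so by (22) the solution is strong before the first extinction.

On later intervals, the first pass with $b_0=1$ shows that $u(t)\in\mathbb V_b$ for all $b<\frac32$ at interior times. We then repeat both passes from such a time.

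### Step 6. Uniqueness

Let $(u^i,\Gamma^i)$, $i=1,2$, be strong solutions that agree at some time. It suffices to show that they agree for a short time afterwards. Both interfaces are then normal graphs $\gamma^i$, of heights $h^i$, well inside a tubular neighbourhood of a smooth reference interface $\Sigma$. Let $x$ be arclength on $\Sigma$, and let $k$ be its curvature. Put $w=u^1-u^2$.

*The interface.* In the area coordinate $y=h-\frac12kh^2$, equation (1) reads
$$y_t=k+\partial_x\Big[\arctan\frac{h_x}{1-kh}+\psi(\gamma)\Big],$$
where we normalize $\psi=0$ on $\partial\Omega$. The arctangent term is a smooth function of $(x,y,y_x)$ with positive $y_x$-derivative. Put $\eta=y^1-y^2$. The trace theorem gives
$$\|\psi^1(\gamma^1)-\psi^2(\gamma^2)\|_{L^2(\Sigma)}\le C\|w\|_0+C\|u^2\|_{L^\infty}\|\eta\|_{L^2}.$$
Subtracting the two equations and testing with $\eta$ therefore yields
$$\frac d{dt}\|\eta\|_{L^2}^2+c\|\eta\|_{H^1}^2\le C(1+\|u^2\|_{L^\infty}^2)\|\eta\|_{L^2}^2+C\|w\|_0^2. \tag{24}$$

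*The fluid.* Let $\mathsf Nv$ be the $L^2(\Sigma)$ norm of the supremum of $|\nabla v|$ along the normal segments of the tubular neighbourhood. The one-dimensional Sobolev inequality, applied on each side of $\Gamma_t^i$, gives
$$(\mathsf Nv)^2\le C\|v\|_1\|v\|_{H^2(\Omega\setminus\Gamma^i_t)}.$$
Put $\varphi=(A^1_t)^{-1}w$ and $\mathcal W=\langle w,\varphi\rangle\asymp\|\varphi\|_1^2$. By (22), $(\mathsf N\varphi)^2\le C\mathcal W^{1/2}\|w\|_0$.

For a fixed $v\in\mathbb V_0$, put $\varphi_t=(A_t^1)^{-1}v$. The interface has bounded speed, so
$$|\langle v,\varphi_t-\varphi_{t'}\rangle|=|\langle(A^1_{t'}-A^1_t)\varphi_t,\varphi_{t'}\rangle|\le C|t-t'|\,\mathsf N\varphi_t\,\mathsf N\varphi_{t'}\le C|t-t'|\,\|v\|_{-1}\|v\|_0.$$
Thus $\mathcal W$ is absolutely continuous, and $\mathcal W'\le2\langle w',\varphi\rangle+C\mathcal W^{1/2}\|w\|_0$.

Test the difference of the fluid equations with $\varphi$. The main term is $\langle A^1_tw,\varphi\rangle=\|w\|_0^2$. The remaining terms satisfy
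$$|\langle u^1\cdot\nabla u^1-u^2\cdot\nabla u^2,\varphi\rangle|\le C(\|u^1\|_{L^\infty}+\|u^2\|_{L^\infty})\|w\|_0\mathcal W^{1/2},$$
$$|\langle(A^1_t-A^2_t)u^2,\varphi\rangle|\le C\|\eta\|_{L^\infty}\,\mathsf Nu^2\,\mathsf N\varphi,\qquad|\langle\mathcal F^1-\mathcal F^2,\varphi\rangle|\le C\|\eta\|_{H^1}\,\mathsf N\varphi.$$
The last bound follows from the identity
$$\langle\mathcal F^1-\mathcal F^2,\varphi\rangle=-\int_\Sigma(\tau^1-\tau^2)\cdot\partial_x[\varphi(\gamma^1)]+\int_\Sigma\partial_x\tau^2\cdot[\varphi(\gamma^1)-\varphi(\gamma^2)].$$

The function $\Lambda=1+\|u^1\|_{L^\infty}^2+\|u^2\|_{L^\infty}^2+(\mathsf Nu^2)^2$ is integrable in time. Use $\|\eta\|_{L^\infty}^2\le C\|\eta\|_{L^2}\|\eta\|_{H^1}$ and Young's inequality. For every $\delta>0$,
$$\mathcal W'+\|w\|_0^2\le\delta\|\eta\|_{H^1}^2+C_\delta\Lambda\,(\mathcal W+\|\eta\|_{L^2}^2).$$
Add a small multiple of (24), and then choose $\delta$ small. Gronwall's inequality gives $w=0$ and $\eta=0$. This completes the proof of Theorem 1. ∎

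## References

- [AM] H. Abels, M. Moser, *Well-posedness of a Navier–Stokes/mean curvature flow system*, arXiv:1705.10832.
- [An] S. Angenent, *Parabolic equations for curves on surfaces I, II*, Ann. of Math. 132 (1990) and 133 (1991).
- [Br] A. Brandt, *Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle*, Israel J. Math. 7 (1969).
- [CWW] S. Cuthbertson, G. Wheeler, V.-M. Wheeler, *Curve shortening flow with an ambient force field*, arXiv:2411.03579.
- [dS] L. de Simon, *Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine*, Rend. Sem. Mat. Univ. Padova 34 (1964).
- [FM] H. Fujita, H. Morimoto, *On fractional powers of the Stokes operator*, Proc. Japan Acad. 46 (1970).
- [GH] M. Gage, R. Hamilton, *The heat equation shrinking convex plane curves*, J. Differential Geom. 23 (1986).
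- [Gr] M. Grayson, *The heat equation shrinks embedded plane curves to round points*, J. Differential Geom. 26 (1987).
- [Hu] G. Huisken, *A distance comparison principle for evolving curves*, Asian J. Math. 2 (1998).
- [KT] K. Kasai, Y. Tonegawa, *A general regularity theory for weak mean curvature flow*, Calc. Var. PDE 50 (2014).
- [LST] C. Liu, N. Sato, Y. Tonegawa, *Two-phase flow problem coupled with mean curvature flow*, Interfaces Free Bound. 14 (2012).
- [LSU] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
- [LT1] Y. Liu, Y. Tonegawa, *Existence of curvature flow with forcing in a critical Sobolev space*, arXiv:2411.18284.
- [LT2] Y. Liu, Y. Tonegawa, *The sharp interface limit of the two-dimensional Navier–Stokes/Allen–Cahn system as a Brakke flow*, arXiv:2611.04631.
- [Ma] Y. Maekawa, *On a free boundary problem for viscous incompressible flows*, Interfaces Free Bound. 9 (2007).
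- [MZ] N. Meyers, W. Ziemer, *Integral inequalities of Poincaré and Wirtinger type for BV functions*, Amer. J. Math. 99 (1977).
- [Oa] J. Oaks, *Singularities and self-intersections of curves evolving on surfaces*, Indiana Univ. Math. J. 43 (1994).
- [Po] A. Poiatti, work of 2026 on De Giorgi-type varifold solutions, as described in [LT2, §1.3].
- [St] R. Strichartz, *Multipliers on fractional Sobolev spaces*, J. Math. Mech. 16 (1967).
- [TT] K. Takasao, Y. Tonegawa, *Existence and regularity of mean curvature flow with transport term in higher dimensions*, Math. Ann. 364 (2016).
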